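\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\Irr}{{\mathrm{Irr}}}
\newcommand{\IBr}{{\mathrm{IBr}}}
\newcommand{\Aut}{{\mathrm{Aut}}}
\newcommand{\Out}{{\mathrm{Out}}}
\newcommand{\GL}{{\mathrm{GL}}}
\newcommand{\SL}{{\mathrm{SL}}}
\newcommand{\supp}{{\mathrm{supp}}}
\newcommand{\Alt}{\mathrm{A}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bF}{\mathbf{F}}

\begin{document}

\title[Characters in blocks]{Blocks have many characters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there is a constant $\delta>0$ such that any block of a finite group whose defect groups have order $n\geq 4$ contains at least $\delta\log_2 n/\log_2\log_2 n$ irreducible characters. This carries the almost logarithmic bounds of Pyber, of Keller, and of Baumeister, Mar\'oti and Tong-Viet from Brauer's Problem 3 over to Brauer's Problem 21. Bounds of this kind were asked for by Moret\'o, Rizo and Schaeffer Fry.
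\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Landau \cite{Landau}, the order of a finite group $G$ is bounded in terms of the number $k(G)$ of its complex irreducible characters. Two of Brauer's problems \cite{Brauer} start from this fact. Problem 3 asks for a good bound. Pyber \cite{Py} found one of the form $k(G)\geq\delta\log|G|/(\log\log|G|)^8$. Keller \cite{Keller} lowered the exponent to $7$, and to $1$ for solvable groups, and Baumeister, Mar\'oti and Tong-Viet \cite{BMT} lowered it to $3+\epsilon$ in general. (Logarithms are to base $2$ unless a base is shown.)

Problem 21 asks whether Landau's theorem holds block by block: is the order of a defect group $D$ of a $p$-block $B$ bounded in terms of the number $k(B)$ of irreducible characters in $B$? K\"ulshammer \cite{Ku} proved this for $p$-solvable groups. K\"ulshammer and Robinson \cite{KR} derived it from the Alperin--McKay conjecture, using the solution of the restricted Burnside problem. Moret\'o, Rizo and Schaeffer Fry \cite{MRS} settled the case of principal blocks, and asked for asymptotically good bounds in the spirit of Problem 3. Very recently Fan \cite{Fan} solved Problem 21 in general, with an explicit bound. Our main result gives a bound of Pyber's type, with exponent $1$, for all blocks.

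\begin{thm}\label{thm1}
There is an absolute constant $\delta>0$ such that, for every prime $p$ and every $p$-block $B$ of a finite group with a defect group $D$ of order at least $4$, we have
$$k(B)\geq\delta\,\frac{\log|D|}{\log\log|D|}.$$
\end{thm}

We are not aware of an earlier bound of this strength, even for arbitrary blocks of solvable groups. We do not decide whether the denominator can be removed.

Let $l(B)$ be the number of irreducible Brauer characters in $B$, and put $s(B)=k(B)-l(B)$. Theorem \ref{thm1} comes from a more precise inequality.

\begin{thm}\label{thm2}
There is an absolute constant $c$ such that every $p$-block $B$ of a finite group with defect group $D$ satisfies
$|D|\leq\big(p\cdot k(B)\big)^{c\cdot s(B)}$.
\end{thm}

In particular a block of defect $d\geq 2$ has at least $\delta d/\log d$ irreducible characters, for some absolute $\delta>0$. The base in Theorem \ref{thm2} has to grow like a power of $k(B)$: if $q$ is a power of $p$, the only $p$-block of $\mathrm{AGL}_1(q)$ has $s(B)=1$ and $|D|=k(B)=q$.

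The proof of Theorem \ref{thm2} uses the classification of finite simple groups, but none of the local-global counting conjectures and no earlier case of Problem 21. To pass from Theorem \ref{thm2} to Theorem \ref{thm1}, and only there, we use the inequality $k(B)\geq 2\sqrt{p-1}$ for blocks of positive defect, conjectured in \cite{HK} and proved in the preprint \cite{Fan}.

Following Pyber, we remove one minimal normal subgroup at a time, and as in \cite{Fan} we count characters by means of Brauer's subsections. The estimates behind \cite{Py,Keller,BMT} do not carry over to blocks, because Clifford theory leads to twisted group algebras, which may have very few simple modules. Our substitute is a theorem on linear groups which holds for every twist.

That theorem is proved in Section \ref{sec:linear}. Section \ref{sec:quasi} bounds a defect group of a quasi-simple group by the number of classes it meets. Section \ref{sec:radical} treats groups with a central solvable radical, and Section \ref{sec:asymptotics} completes the proofs of Theorems \ref{thm1} and \ref{thm2}. Our reference for blocks is \cite{Na}. The constants $c_i$, and those implied by $O(\cdot)$, are absolute.

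\section{Linear groups}\label{sec:linear}

Let $H$ be a finite group, $Z$ a central $p'$-subgroup of $H$, and $\zeta$ a linear character of $Z$. For $Z\leq X\leq H$ let $l_\zeta(X)=|\IBr(X|\zeta)|$ be the number of irreducible Brauer characters of $X$ over $\zeta$. For a finite $\FF_p[H/Z]$-module $V$ put
$$\nu=\nu(H,V)=\sum_{v}l_\zeta(H_v),\qquad \kappa=\kappa(H,V)=l_\zeta(H)+\nu(H,V),$$
where $v$ runs over representatives of the $H$-orbits on $V\setminus\{0\}$ and $H_v$ is the stabilizer of $v$. Thus $H$ has at most $\nu$ non-zero orbits and at most $\kappa$ orbits in all. If $V\neq0$ then $\kappa\geq2$. The aim of this section is the following.

\begin{thm}\label{th:linear}
There is a constant $c_1$ such that $|V|\leq\kappa^{c_1\nu}$.
\end{thm}

An example shows the effect of the twist. Let $H$ be the group of order $(p-1)^{t+1}$ generated by elements $z,x_1,\dots,x_t$ of order $p-1$, where $z$ is central and $[x_i,x_j]=z$ for $i<j$. Let $x_i$ multiply the $i$th coordinate of $V=\FF_p^t$ by a primitive root, and let $\zeta$ be faithful on $Z=\langle z\rangle$. Then $l_\zeta(H_v)$ is $1$ or $p-1$ according as $v$ has an even or an odd number of zero coordinates. So the block of $V\rtimes H$ over $\zeta$ has defect group $V$ and only $\kappa=2^{t-1}p$ characters. In particular Keller's polynomial bound \cite{Keller} for solvable groups with trivial Frattini subgroup has no twisted analogue.

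We begin with three lemmas on the numbers $l_\zeta$.

\begin{lem}\label{l:index}
Let $Z\leq Y\leq X\leq H$.
\begin{enumerate}
\item[(i)] $l_\zeta(Y)\leq|X:Y|\,l_\zeta(X)$.
\item[(ii)] If $Y\unlhd X$ and $X/Y$ is a cyclic $p'$-group, then $|X:Y|\leq l_\zeta(X)\,l_\zeta(Y)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) For each simple $Y$-module $M$ over $\zeta$ choose a simple quotient $M'$ of the induced module. Then $M$ embeds in the restriction of $M'$, and $\dim M\geq\dim M'/|X:Y|$. So each $M'$ is chosen at most $|X:Y|$ times.

(ii) Let $\varphi\in\IBr(Y|\zeta)$. Then $|X:X_\varphi|\leq l_\zeta(Y)$. Also $\varphi$ has $|X_\varphi:Y|$ extensions to $X_\varphi$, and these induce to distinct members of $\IBr(X|\zeta)$.
\end{proof}

\begin{lem}\label{l:additive}
If $U$ is a submodule of $V$, then $\nu(H,U)+\nu(H,V/U)\leq\nu(H,V)$.
\end{lem}

\begin{proof}
The set $\IBr(X|\zeta)$ is a basis of the space of class functions $f$ on the $p$-regular elements of $X$ with $f(xz)=f(x)\zeta(z)$ for $z\in Z$. Hence $l_\zeta(X)$ is the number of classes of $p$-regular elements $xZ$ of $X/Z$ which are \emph{good} in $X$, meaning that $\zeta([x,g])=1$ whenever $g\in X$ and $[x,g]\in Z$. So $\nu(H,V)$ counts the $H$-orbits of pairs $(v,xZ)$ with $v\neq0$ and with $xZ\in H_v/Z$ both $p$-regular and good in $H_v$.

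Let $(v+U,xZ)$ be such a pair for $V/U$. Since $xZ$ has order prime to $p$, we may choose $v$ to be fixed by $x$. As $H_v\leq H_{v+U}$, the element $xZ$ is good in $H_v$. In this way different orbits for $V/U$ give different orbits for $V$, none of which has $v\in U$.
\end{proof}

\begin{lem}\label{l:clifford}
Let a finite group $G$ act linearly on $V$ with kernel $K$, and let $\varphi\in\IBr(K)$. For $K\leq X\leq G$ let $l_\varphi(X)$ be the number of irreducible Brauer characters of $X$ lying over some $G$-conjugate of $\varphi$. Then there is a triple $(H,Z,\zeta)$ as above such that $H/Z$ acts faithfully on $V$,
$$l_\zeta(H)=l_\varphi(G)\quad\text{and}\quad\nu(H,V)=\sum_v l_\varphi(G_v),$$
where $v$ runs over representatives of the non-zero $G$-orbits.
\end{lem}

\begin{proof}
By \cite[Theorem 8.28]{Na}, the modular character triple $(G_\varphi,K,\varphi)$ is isomorphic to a triple $(H,Z,\zeta)$ with $Z$ a central $p'$-subgroup. Let $H$ act through $H/Z\cong G_\varphi/K$. The first equality is the Clifford correspondence. By the same correspondence, each side of the second is the sum of the numbers $|\IBr(G_v\cap G_\psi|\psi)|$ over the $G$-orbits of pairs $(v,\psi)$ with $v\neq0$ and $\psi$ conjugate to $\varphi$.
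\end{proof}

Next we need two facts about simple groups. Finitely many simple groups can always be absorbed into the constants, so from now on we disregard sporadic groups, exceptional isomorphisms and exceptional multipliers. A simple group of Lie type in characteristic $p$ is written as $S=\bG^F/\bZ(\bG^F)$, with $\bG$ simple and simply connected of rank $r$. We let $q_0$ be the absolute value of the eigenvalues of $F$ on the weight lattice. Then $\bG^F$ has $q_0^r$ irreducible Brauer characters, $\log|S|=O(r^2\log q_0)$ and $|\Out(S)|=O(r\log q_0)$.

\begin{lem}\label{l:component}
Let $L$ be a component of a finite group $G$, let $S=L/\bZ(L)$, and let $E$ be the product of all components of $G$. Fix $\psi\in\IBr(E)$. Let $\Psi$ consist of the members of $\IBr(E)$ which have the same constituents as $\psi$ on $\bZ(E)$ and on each component other than $L$. Suppose that $\Psi$ meets at most $k$ orbits of $G$, where $k\geq2$.
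\begin{enumerate}
\item[(i)] If $S=\Alt_n$, then $n=O(k)$.
\item[(ii)] If $S$ is of Lie type in characteristic $p$, then $q_0^r\leq k^{O(1)}$.
\end{enumerate}
\end{lem}

\begin{proof}
View a member of $\IBr(E)$ as a product of Brauer characters of the universal covers of the components. The multiset of the orbits of its factors under the automorphism groups of these covers is preserved by $G$. The members of $\Psi$ differ only in the factor belonging to $L$, which runs over $\IBr(L|\xi)$ for some $\xi\in\IBr(\bZ(L))$. Therefore
\begin{equation}\label{eq:out}
|\IBr(L|\xi)|\leq k\,|\Out(S)|.
\end{equation}

(i) Here $|\bZ(L)|\leq2$. The elements of $S$ of order $3$ (of order $5$ if $p=3$) are $p$-regular and good, so $|\IBr(L|\xi)|\geq\lfloor n/5\rfloor$.

(ii) By \eqref{eq:out} it is enough to show that $|\IBr(\bG^F|\xi)|\geq q_0^{r/2}/(r+1)$. This is clear if $\bZ(\bG^F)=1$. Otherwise $q_0$ is an integer, and by Steinberg's theorem the simple modules are labelled by the weights $\sum a_i\omega_i$ with $0\leq a_i<q_0$. Every non-trivial character of $\bZ(\bG^F)$ is the restriction of a minuscule fundamental weight. So each weight with all $a_i\leq q_0-2$ can be brought over $\xi$ by adding at most one $\omega_i$. This gives at least $(q_0-1)^r/(r+1)$ modules, which suffices if $q_0\geq3$. If $q_0=2$, then the center has order $3$. We reserve two fundamental weights for the adjustment and obtain $2^{r-2}$ modules.
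\end{proof}

\begin{lem}\label{l:small}
For every $b>0$ there is a $b'$ with the following property. Let $U$ be a vector space over a finite field $\FF_q$ of characteristic $p$, let $L\leq\GL(U)$ be quasi-simple and absolutely irreducible, and let $S=L/\bZ(L)$. If $|U|\leq|S|^b$ and $|S|\geq b'$, then one of the following holds.
\begin{enumerate}
\item[(i)] $S=\Alt_n$, $\dim U\geq n-2$, and $L$ has a non-zero orbit of length at most $n^2$.
\item[(ii)] $S$ is of Lie type in characteristic $p$, $\dim U\geq r/b'$, and $L$ has a non-zero orbit of length at most $q_0^{b'r}$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\dim U\leq b\log|S|$. For large $|S|$, the bounds of Landazuri and Seitz \cite{LS} exclude the groups of Lie type in characteristic other than $p$. If $S=\Alt_n$, then $\dim U\leq bn\log n$. Faithful irreducible modules of $2.\Alt_n$ have dimension exponential in $n$ (see \cite[\S5.3]{KL}). For large $n$, the only non-trivial irreducible $\Alt_n$-module of dimension at most $n(n-5)/4$ is the fully deleted permutation module \cite[Theorem 7]{James}. The difference of two basis vectors of the permutation module now gives (i).

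Let $S$ be of Lie type in characteristic $p$. If $r$ is bounded in terms of $b$, any non-zero orbit will do. So let $\bG$ be classical of large rank. Over $\overline{\FF}_p$ the module $U$ is the restriction of a simple $\bG$-module with highest weight $\lambda\neq0$. By \cite[Proposition 5.4.6]{KL} on fields of definition, $\log q_0\leq\log q\cdot\log\dim U$. Since $\dim U\cdot\log q\leq b\log|S|$, we get $\dim U=O(br^2\log\dim U)$, and so $\dim U<r^3$.

If $\lambda$ involves $\omega_i$, then $\dim U$ is at least the length of the Weyl group orbit of $\omega_i$. This length is $\binom{r+1}{i}$ in type $A$. In the other types it is $2^i\binom ri$, except that it is $2^{r-1}$ for the half-spin weights. Hence $\dim U>r$, and $\lambda$ involves only nodes $i\leq3$ and, in type $A$, nodes $i\geq r-2$. Deleting all these nodes gives an $F$-stable parabolic subgroup $\bP$. The group $[\bP,\bP]^F$ has index $q_0^{O(r)}$ in $\bG^F$ and fixes a highest weight vector. Therefore it fixes a non-zero vector of $U$.
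\end{proof}

The next lemma is the main step.

\begin{lem}\label{l:orbit}
If $H/Z$ acts faithfully and irreducibly on $V$, then $H$ has a non-zero orbit of length at most $\kappa^{O(1)}$.
\end{lem}

\begin{proof}
Write $V=W_1\oplus\dots\oplus W_t$, where $H$ permutes the non-zero summands $W_i$ and $t$ is as large as possible. The stabilizer $H_1$ of $W=W_1$ induces a primitive irreducible group $X$ on $W$. Counting non-zero components of vectors shows that $t\leq\kappa$. So it is enough to find a non-zero $X$-orbit on $W$ of length at most $\kappa^{O(1)}$. We may assume that $|W|>\kappa^{16}$ and that $|W|$ exceeds any fixed constant.

Let $H_0$ be the kernel of the action of $H$ on the set of summands, and let $N\unlhd X$ be the group it induces on $W$. From $|W|^t\leq\kappa|H/Z|\leq\kappa\,t!\,|N|^t$ we get
\begin{equation}\label{eq:N}
|W|\leq\kappa^2|N|.
\end{equation}
Let $\FF_q$ be maximal among the subfields of $\mathrm{End}(W)$ normalized by $X$, and let $d$ be the dimension of $W$ over $\FF_q$.

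(i) Suppose that $d=1$. Let $K$ be the kernel of $H_1$ on $W$, and let $Y/K=X\cap\FF_q^\times$. For $0\neq w\in W$ we have $H_w\leq H_1$ and $H_w\cap Y=K$. Thus $|H_w:K|\leq\log q$ and $|H:Y|\leq t\log q$. By Lemma \ref{l:index},
$$|Y:K|\leq l_\zeta(K)\,l_\zeta(Y)\leq(\kappa\log q)(\kappa^2\log q).$$
Now \eqref{eq:N} gives $q\leq\kappa^5(\log q)^3$, so $|W|\leq\kappa^{O(1)}$. From now on let $d\geq2$.

(ii) We find a large component of $N$. If $M\unlhd X$ and $M\leq\GL_d(q)$, then $W$ is homogeneous under $M\FF_q^\times$ by primitivity. So $\FF_q[M]$ is a simple algebra, and its center is $\FF_q$ by the choice of $\FF_q$. In particular $M$ is scalar if it is abelian.

Let $N_0=N\cap\GL_d(q)$ and $A=N\cap\FF_q^\times$. By P.~Hall's theorem (see \cite[\S1]{MW}), the Fitting subgroup $\bF(N_0)$ is a central product of $A$ and extraspecial groups; say $|\bF(N_0):A|=e^2$. Let $L_1,\dots,L_a$ be the components of $N$, which lie in $N_0$, and put $S_i=L_i/\bZ(L_i)$. Applying the previous paragraph to $\bF(N_0)$ and to $L_1\cdots L_a$, we see that $\FF_q[\bF(N_0)]$ and the $\FF_q[L_i]$ are commuting full matrix algebras over $\FF_q$. Their degrees $e$ and $d_i\geq2$ satisfy $ed_1\cdots d_a\leq d$. In particular $a\leq\log d$.

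Let $N_1$ consist of the elements of $N_0$ which centralize $\bF(N_0)$ and normalize each $L_i$. The group $\bF(N_0)$ has $2^{O((\log d)^2)}$ automorphisms centralizing $A$, so $|N_0:N_1|\leq2^{O((\log d)^2)}$. Since the generalized Fitting subgroup of $N_0$ contains its centralizer, $N_1/A$ embeds in $\prod\Aut(S_i)$. Simple groups are $2$-generated, so $|\Aut(S_i)|\leq|S_i|^2$. By \eqref{eq:N},
$$|W|\leq\kappa^2\cdot q\log q\cdot2^{O((\log d)^2)}\prod_{i=1}^a|S_i|^2\leq|W|^{3/4}\prod_{i=1}^a|S_i|^2 .$$
Thus $\prod|S_i|\geq|W|^{1/8}$. If $d$ is bounded, so is $a$. If $d$ is large, note that at most two of the $d_i$ exceed $d^{1/3}$. As $|S_i|\leq q^{d_i^2}$, the other factors contribute at most $q^{d^{2/3}\log d}\leq|W|^{1/16}$ to the product. In both cases $N$ has a component $L$, with simple quotient $S$, such that
\begin{equation}\label{eq:S}
|W|\leq|S|^{c_2}.
\end{equation}

(iii) We show that $H$ also has a component with simple quotient $S$. Let $M$ be the product of the $L_i$ with $S_i\cong S$. As $|W|$ is large, \eqref{eq:S} gives $|S|>|N_0:N_1|$. Since the groups $\Out(S_i)$ are solvable, $S$ is not a composition factor of $N/M$. Now $H_0/Z$ is a subdirect product of $t$ copies of $N$. Let $J$ be its intersection with $M^t$. Then $(H_0/Z)/J$ is a subdirect product of copies of $N/M$, so it has no composition factor $S$. It follows that $J$ projects onto each copy of $M$. Hence $J$ is a central extension of a direct power of $S$. As $J$ is subnormal in $H/Z$, the claim follows.

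(iv) Apply Lemma \ref{l:component} to this component of $H$, with $\psi$ lying under a member of $\IBr(H|\zeta)$. Every member of $\Psi$ then lies under a member of $\IBr(H|\zeta)$, so we may take $k=\kappa$.

Write $W=U\otimes_{\FF_q}U'$, where $L$ acts absolutely irreducibly on $U$ and trivially on $U'$. By \eqref{eq:S}, Lemma \ref{l:small} applies to $U$ with $b=c_2$. In both of its cases Lemma \ref{l:component} shows that $|\Out(S)|$, $\log|S|$ and the length of the $L$-orbit of some $0\neq u\in U$ are at most $\kappa^{O(1)}$, and that $\log|S|=O(\dim U\cdot\log\kappa)$. By \eqref{eq:S} again,
$$\log|U'|=\log|W|/\dim U=O(\log\kappa).$$
The centralizer $C$ of $L$ in $X\cap\GL_d(q)$ acts on the factor $U'$ only, and
$$|X:LC|\leq\log q\cdot a\cdot|\Out(S)|\leq\log|W|\cdot|\Out(S)|\leq\kappa^{O(1)}.$$
So for $0\neq u'\in U'$ the $X$-orbit of $u\otimes u'$ has length at most $|X:LC|\,|u^L|\,|U'|\leq\kappa^{O(1)}$.
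\end{proof}

The last ingredient is the familiar fact that the diameter of an orbital graph of a primitive group is less than the rank of the group.

\begin{proof}[\textbf{Proof of Theorem \ref{th:linear}}]
Choose $c_1$ so that the orbit $\mathcal O$ in Lemma \ref{l:orbit} satisfies $|\mathcal O|+1\leq\kappa^{c_1}$. We use induction on $\dim V$, the case $V=0$ being trivial. By Lemma \ref{l:clifford}, with $\varphi$ chosen over $\zeta$, we may make $H/Z$ faithful without increasing $\nu$ or $\kappa$. If $V$ is then reducible, we are done by Lemma \ref{l:additive} and induction.

Otherwise let $\Sigma_j$ be the set of sums of at most $j$ elements of $\mathcal O$. These sets are $H$-invariant, and by irreducibility they increase strictly until they reach $V$. There are at most $\nu$ non-zero orbits, so $\Sigma_\nu=V$. Hence $|V|\leq(|\mathcal O|+1)^\nu\leq\kappa^{c_1\nu}$.
\end{proof}

\section{Quasi-simple groups}\label{sec:quasi}

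Let $L$ be a quasi-simple group whose center has order prime to $p$, and let $S=L/\bZ(L)$. Let $Q\neq1$ be a defect group of a $p$-block of $L$, identified with its image in $S$. Let $m$ be the number of $\Aut(S)$-orbits on $S\setminus\{1\}$ which meet $Q$. Clearly the exponent of $Q$ divides $p^m$.

\begin{thm}\label{th:quasi}
There is a constant $c_3$ such that $|Q|\leq q_0^{c_3rm}$ if $S$ is of Lie type in characteristic $p$, and $|Q|\leq p^{c_3m}$ otherwise.
\end{thm}

Outside the defining characteristic we need no description of the blocks of $L$. The following property of defect groups is enough.

\begin{lem}\label{l:closure}
If $R\leq Q$, then $\bO_p(\bN_S(R))$ is conjugate in $S$ to a subgroup of $Q$.
\end{lem}

\begin{proof}
As $\bZ(L)$ is a $p'$-group, we may work in $L$. Since $R\leq Q$, our block is induced from a block of $\bN_L(R)$. A defect group of the latter contains $\bO_p(\bN_L(R))$ and lies in a conjugate of $Q$; see \cite[4.8, 4.13 and 4.14]{Na}.
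\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:quasi}}]
If $S$ is classical with natural module $\mathcal V$ of dimension $n\geq9$, let $\widehat S$ be the corresponding group $\SL(\mathcal V)$, $\mathrm{SU}(\mathcal V)$, $\mathrm{Sp}(\mathcal V)$ or $\Omega(\mathcal V)$. As usual, the support $\supp(x)$ of $x\in\widehat S$ is the codimension of a largest eigenspace of $x$ over the algebraic closure. It depends only on the $\Aut(S)$-orbit of the image of $x$ in $S$.

(i) Let $S$ be of Lie type in characteristic $p$. Since $\log|Q|=O(r^2\log q_0)$, we have to show that $r=O(m)$, and we may assume that $S$ is classical with $n\geq9$. By \cite{Hu}, $Q$ is a Sylow $p$-subgroup. A Levi subgroup of $\widehat S$ contains $\SL_j(q_0)$ with $j=\lfloor n/2\rfloor-1$. The unipotent elements of this subgroup with one non-trivial Jordan block have $j-1$ different supports. So $m\geq j-1$.

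(ii) Let $S=\Alt_n$. For $x\in Q$ let $C_x$ be the group of even permutations in the group generated by the cycles of $x$. It is a normal $p$-subgroup of $\bN_S(\langle x\rangle)$, so by Lemma \ref{l:closure} it is conjugate into $Q$. If $x$ has order $p$, the products of $2,4,\dots$ of its cycles show that it has at most $2m+1$ non-trivial cycles. For general $x$, the group $C_x$ has an element of order dividing $p$ which moves all but at most two of the points moved by $x$. So no element of $Q$ moves more than $p(2m+2)$ points. By the orbit counting lemma, some element of $Q$ moves at least half of the points moved by $Q$. Thus $Q$ moves at most $4p(m+1)$ points, and $\log_p|Q|\leq4p(m+1)/(p-1)\leq16m$.

(iii) Let $S$ be of Lie type in characteristic other than $p$, and either exceptional or classical with $n\leq8$. The adjoint representation is faithful of degree at most $248$, and over the algebraic closure its restriction to $Q$ is monomial. The diagonal subgroup of $Q$ has order at most $p^{248m}$ and index at most $p^{248}$.

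(iv) Finally let $S$ be classical in characteristic other than $p$, with $n\geq9$. Let $\widehat Q$ be the Sylow $p$-subgroup of the preimage of $Q$ in $\widehat S$. Let $A$ be a maximal abelian normal subgroup of $\widehat Q$, so that $\bC_{\widehat Q}(A)=A$, and let $R$ be its image in $Q$. Collecting the irreducible $A$-submodules of $\mathcal V$ according to their kernels, we get
$$\mathcal V=\bC_{\mathcal V}(A)\oplus\mathcal V_1\oplus\dots\oplus\mathcal V_w.$$
This sum is orthogonal if $\mathcal V$ carries a form. Let $A_i$ be the cyclic group induced by $A$ on $\mathcal V_i$, acting trivially on the other summands. It consists of isometries. The $p$-group $(A_1\times\dots\times A_w)\cap\widehat S$ is normal in $\bN_{\widehat S}(A)$, and this normalizer maps onto $\bN_S(R)$. By Lemma \ref{l:closure}, the image of this $p$-group is conjugate into $Q$.

For $j\geq1$ let $w_j$ be the number of $i$ with $|A_i|\geq p^j$, and put $h=\lfloor w_j/6\rfloor$. Among the corresponding $\mathcal V_i$ choose $3h$ of smallest dimension and arrange them in $h$ triples. Their sum has dimension at most $n/2$. The full isometry group modulo $\widehat S$ is abelian of rank at most $2$, and any homomorphism from $(\mathbb Z/p^j\mathbb Z)^3$ to such a group has an element of order $p^j$ in its kernel. So for each triple, the product of the three groups $A_i$ contains an element of $\widehat S$ of order $p^j$. Call these elements $x_1,\dots,x_h$. The supports of the elements $(x_1\cdots x_b)^{p^{j-1}}$, for $1\leq b\leq h$, are the codimensions of their fixed spaces. They are therefore positive and distinct. Thus $Q$ meets at least $h$ orbits of $\Aut(S)$ on elements of order $p^j$. We obtain $\sum_j\lfloor w_j/6\rfloor\leq m$, and so
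$$\sigma:=\sum_{i=1}^w\min\{\log_p|A_i|,m\}=\sum_{j=1}^m w_j\leq11m.$$

Now $|R|\leq|A:A^{p^m}|$. This is the number of elements of $A$ of order dividing $p^m$, which is at most $p^\sigma$. The subgroup $Q_1$ of $\widehat Q$ which stabilizes every $\mathcal V_i$ has index at most $p^w$. The group $Q_1/A$ embeds in $\prod\Aut(A_i)$ and has exponent dividing $p^m$, so its order is at most $p^{\sigma+w}$. As $w\leq\sigma$, we conclude that $|Q|\leq p^{4\sigma}\leq p^{44m}$.
\end{proof}

\section{Groups with a central solvable radical}\label{sec:radical}

Let $B$ be a $p$-block of a finite group $G$ with defect group $D$. For a $p$-element $u$ let $l_B(u)$ be the sum of the numbers $l(b)$ over the blocks $b$ of $\bC_G(u)$ with $b^G=B$. It is positive exactly when $u$ is conjugate into $D$. By Brauer's second main theorem (see \cite[Chapter 5]{Na}), the span of $\Irr(B)$ is the direct sum of its subspaces supported on the $p$-sections of $G$, and the subspace for the section of $u$ has dimension $l_B(u)$. In particular
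\begin{equation}\label{eq:brauer}
s(B)=\sum_{u\neq1}l_B(u),
\end{equation}
where $u$ runs over representatives of the classes of non-trivial $p$-elements. So $D$ meets at most $s(B)$ non-trivial classes of $G$.

\begin{thm}\label{th:radical}
Suppose that $\bF(G)$ is a central $p'$-subgroup, that $B$ covers a unique block of the product $E$ of the components of $G$, and that $D$ meets every component non-trivially. Then $|D|\leq(p\cdot k(B))^{c_4s(B)}$.
\end{thm}

Outer automorphisms are handled by a result from coding theory. Call the multiset of the orders of the coordinates of an element of a direct product its \emph{type}.

\begin{lem}\label{l:code}
Let $A$ be a $p$-subgroup of a direct product of at most $t$ cyclic groups, where $t\geq1$. If the non-trivial elements of $A$ have at most $s$ types, then $|A|\leq(pt)^s$.
\end{lem}

\begin{proof}
Let $\Omega_j$ be the subgroup of elements of $A$ of order dividing $p^j$. The map $x\mapsto x^{p^{j-1}}$ identifies $\Omega_j/\Omega_{j-1}$ with a linear code in $\FF_p^t$. The weight of the image of $x$ is the number of coordinates of $x$ of order $p^j$. So if this code has $s_j$ non-zero weights, then $\sum_js_j\leq s$. By Delsarte's bound \cite{De}, such a code has at most $\sum_{i\leq s_j}\binom ti(p-1)^i\leq(pt)^{s_j}$ words.
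\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{th:radical}}]
We may assume that $D\neq1$. Put $k=k(B)$ and $s=s(B)\geq1$. Let $L_1,\dots,L_t$ be the components of $G$, with simple quotients $S_i$. Our hypothesis gives $\bC_G(E)=\bF(G)$. By \cite[Theorem 9.26]{Na}, $D\cap E$ is a defect group of the block $b$ of $E$ covered by $B$. Since $\bZ(E)$ is a $p'$-group, $D\cap E=Q_1\times\dots\times Q_t$, where $Q_i\neq1$ is a defect group of a block of $L_i$. Define $m_i$ for $Q_i$ as in Section \ref{sec:quasi}.

For each isomorphism type $S$ among the $S_i$, label the $\Aut(S)$-orbits on $S$ by distinct non-negative integers, with $0$ for the identity. The sum of the labels of the coordinates of an element of $\prod S_i$ is invariant under $G$. Raising one label at a time, we see that it takes at least $\sum m_i$ positive values on $D\cap E$. Hence
\begin{equation}\label{eq:m}
t\leq\sum_{i=1}^tm_i\leq s.
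\end{equation}

Suppose that $S_i$ is of Lie type in characteristic $p$. By \cite{Hu}, the irreducible Brauer characters of $L_i$ over a given central character lie in one block, apart from the Steinberg character. So if we take $L=L_i$ and $\psi\in\IBr(b)$ in Lemma \ref{l:component}, then at most one member of $\Psi$ lies outside $b$. Each member of $\IBr(b)$ lies under a member of $\IBr(B)$. Thus $\Psi$ meets at most $l(B)+1\leq k$ orbits of $G$, and $q_0^r\leq k^{O(1)}$. Theorem \ref{th:quasi} now gives $|Q_i|\leq(pk)^{O(m_i)}$ for every $i$. By \eqref{eq:m}, we have $|D\cap E|\leq(pk)^{O(s)}$.

It remains to bound $|D:D\cap E|$. For each type $S$ fix normal subgroups $1=O_0\leq O_1\leq O_2\leq O_3=\Out(S)$ of $\Out(S)$ such that each factor is cyclic or has order at most $6$; see \cite[Theorem 2.5.12]{GLS}. Let $D_j$ consist of the elements of $D$ which normalize every $S_i$ and map into $O_j$ in every $\Out(S_i)$. Then $D_0=D\cap E$ and $|D:D_3|\leq p^t$.

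For $1\leq j\leq3$, the group $D_j/D_{j-1}$ embeds in the product of the $t$ groups $O_j/O_{j-1}$. Let $A$ be its projection to the product of those which are cyclic. The kernel of this projection has order at most $6^t$. Elements of $D_j$ which are conjugate in $G$ have images of the same type in $A$. So $|A|\leq(pt)^s$ by Lemma \ref{l:code}. Therefore $|D:D\cap E|\leq p^t6^{3t}(pt)^{3s}$, and the theorem follows from $t\leq s\leq k$.
\end{proof}

\section{Asymptotics}\label{sec:asymptotics}

We keep the notation $G$, $B$ and $D$. First we translate Theorem \ref{th:linear} into a statement about blocks.

\begin{lem}\label{l:step}
Let $V$ be an elementary abelian normal $p$-subgroup of $G$, and let $\overline B$ be a block of $G/V$ contained in $B$. Then $|V|\leq k(B)^{c_1(s(B)-s(\overline B))}$.
\end{lem}

\begin{proof}
Let $v$ run over representatives of the non-trivial $G$-classes in $V$. The functions in the span of $\Irr(\overline B)$ which vanish on $p$-regular elements form a space of dimension $s(\overline B)$. Viewed on $G$, they vanish on every element whose $p$-part lies in $V$. Hence the decomposition behind \eqref{eq:brauer} gives
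$$\sum_vl_B(v)\leq s(B)-s(\overline B).$$

Let $K=\bC_G(V)$, and let $b$ be any block of $K$ covered by $B$. For $K\leq X\leq G$, the only block of $X$ covering $b$ is $b^X$, by \cite[Corollary 9.21]{Na}. In particular $b^G=B$. So for $u\in V$ the block of $\bC_G(u)$ covering $b$ induces to $B$. This applies to all $G$-conjugates of $b$. Taking $\varphi\in\IBr(b)$, we get $l_\varphi(\bC_G(u))\leq l_B(u)$ for every $u\in V$, in the notation of Lemma \ref{l:clifford}. That lemma provides a triple $(H,Z,\zeta)$ with $\nu(H,V)\leq s(B)-s(\overline B)$ and $\kappa(H,V)\leq k(B)$. Now apply Theorem \ref{th:linear}.
\end{proof}

The following is the standard reduction of Fong.

\begin{lem}\label{l:fong}
Without changing $k(B)$, $l(B)$ or $|D|$, we may assume that either $\bO_p(G)\neq1$ or the hypotheses of Theorem \ref{th:radical} hold.
\end{lem}

\begin{proof}
Among all pairs $(G,B)$ with these three invariants choose one with $|G:Z|$ minimal, where $Z=\bO_{p'}(\bZ(G))$. By the Fong--Reynolds theorem \cite[Theorem 9.14]{Na}, $B$ covers a unique block of each normal subgroup. Let $N\unlhd G$ with $N\cap D=1$. Then the block of $NZ$ covered by $B$ is $G$-stable and has defect zero. By Fong's second reduction, in the general form contained in \cite{KP}, $B$ is Morita equivalent to a block of a central extension of $G/NZ$ by a $p'$-group, with defect groups isomorphic to $D$. Minimality forces $N\leq Z$.

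Suppose that $\bO_p(G)=1$. Then $\bF(G)\leq Z$. Also the normal closure $N$ of any component meets $D$ non-trivially. The group $D\cap N$ is the product of the intersections of $D$ with the components in $N$. These intersections have equal orders, because the block of $N$ covered by $B$ is $G$-stable. So none of them is trivial.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Put $c=\max\{c_1,c_4\}$ and use induction on $|D|$. By Lemma \ref{l:fong} and Theorem \ref{th:radical}, we may assume that $G$ has an elementary abelian normal $p$-subgroup $V\neq1$. By \cite[Theorem 9.9]{Na}, $B$ contains a block $\overline B$ of $G/V$ with defect group $D/V$. Since $k(\overline B)\leq k(B)$, Lemma \ref{l:step} and induction give
$$|D|=|V|\,|D/V|\leq k(B)^{c(s(B)-s(\overline B))}\big(p\cdot k(\overline B)\big)^{c\,s(\overline B)}\leq\big(p\cdot k(B)\big)^{c\,s(B)}.$$
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}}]
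Put $k=k(B)$. By \cite{Fan} we have $k\geq2\sqrt{p-1}$, so $p\leq k^2$. Theorem \ref{thm2} gives $\log|D|\leq3ck\log k$. If $k\leq\log|D|$, it follows that $k\geq\log|D|/(3c\log\log|D|)$. If $k>\log|D|$, the required inequality holds for any $\delta\leq1$.
\end{proof}

The same method also applies to whole groups. If $V$ is an abelian minimal normal subgroup of $G$, then with $Z=1$ we have $\nu(G,V)\leq k(G)-k(G/V)$ and $\kappa(G,V)\leq k(G)$. So by Theorem \ref{th:linear} the solvable radical of $G$ has order at most $k(G)^{c_1k(G)}$. Its index is less than $3^{k(G)}$ by \cite[Theorem 1.2]{BMT}. This gives \cite[Theorem 1.1]{BMT} with $1$ in place of $3+\epsilon$.

\end{document}
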